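\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{exa}{Example}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Immersions and positive Ricci curvature on products with a five-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $M\times S^k$ admits a metric of positive Ricci curvature for
every closed, simply connected, stably parallelizable manifold $M$ and every
$k\ge5$. No curvature assumption is made on $M$, and the bound on $k$ depends
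neither on $M$ nor on its dimension. More generally, a $2$-connected immersion
of codimension at least three into a closed manifold of positive Ricci
curvature yields such metrics on sphere bundles over the immersed manifold.
The main step removes self-intersections of all multiplicities while keeping
a weighted Ricci tensor positive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1963 A.~Lichnerowicz \cite{Lic} showed that a closed spin manifold of
positive scalar curvature has no harmonic spinors. Friedrich's inequality
\cite{Fr} makes this quantitative, and Kirchberg \cite{Ki} obtained vanishing
theorems and eigenvalue bounds which involve the whole Ricci tensor. Such
estimates raise the question of how much more the Ricci tensor restricts a
manifold than its trace does. A closed simply connected manifold of dimension
at least five admits positive scalar curvature unless it is spin and the
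$KO$-valued index of its Dirac operator is nonzero (see \cite{GL}, \cite{St}).
For positive Ricci curvature there is no further obstruction in rational spin
bordism \cite{HH}. On a given manifold, however, existence is hard to prove.
The surgery theorems of \cite{SY}, \cite{Wr} need a special metric around the
surgery sphere, and their applications mainly concern plumbings, highly
connected manifolds and connected sums of bundles (see \cite{CW}, \cite{Re}).

The simplest test case is the product
\begin{equation}\label{prod}
M\times S^k,\qquad k\ge2,
\end{equation}
where $M$ is closed and simply connected. It always has positive scalar
curvature, so the Dirac operator gives no obstruction. It has positive Ricci
curvature if $M$ has, and the same holds for sphere bundles \cite{Na}. By Lott
\cite{Lo}, it suffices that $M$ carries a metric and a function $f$ with
\begin{equation}\label{BE}
\Ric+\Hess f-\tfrac1k\,df^2>0 .
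\end{equation}
Recently (\ref{BE}) was established for simply connected spin $5$-manifolds
by Reiser and Tripaldi \cite{RT} and for homotopy spheres by Li \cite{Li},
with $k$ sufficiently large depending on $M$.

In this paper we prove that \emph{the product (\ref{prod}) has positive Ricci
curvature for all $k\ge5$ whenever $M$ is stably parallelizable}
(Theorem \ref{five}). This follows from an existence theorem whose hypotheses
on $M$ concern only its tangent bundle, $\pi_1$ and $\pi_2$
(Theorem \ref{main}). For an arbitrary tangent bundle we obtain the bound
$k\ge2\dim M-1$. We do not decide whether the index of the Dirac operator is
the only obstruction on $M$ itself.

Instead of solving (\ref{BE}) on $M$, we immerse $M$ with codimension three in
a sphere. We then change the sphere near the multiple points until $M$ is
embedded, and cut away everything except a tubular neighbourhood of $M$.
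Several ingredients have antecedents. The cutting in Section 2 is related to
the surgery of Sha and Yang \cite{SY}. That a weight allows local changes of
the topology at a point is due to Hupp, Naber and Wang \cite{HNW} (see also
\cite{RT}). Slowly varying cones appear in \cite{CN}, and at an isolated double
point our modification is topologically the Norman trick \cite{No}. The new
step is Theorem \ref{sep}, which treats multiple points of every multiplicity
and dimension at once, with no geometric condition on the immersion.

\section{The basic curvature condition and first applications}

We write $\Delta=\operatorname{tr}\Hess$. Second fundamental forms of
boundaries are taken so that a Euclidean ball is convex. A map of connected
spaces is \emph{$2$-connected} if it is bijective on $\pi_1$ and onto on
$\pi_2$. For a function $f$ on a Riemannian manifold $(Y^n,g)$ we put
\[
\Ric_f:=\Ric+\Hess f-\tfrac12\,df^2,\qquad
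\Delta_f\varphi:=\Delta\varphi-\langle df,d\varphi\rangle .
\]
We call a compact manifold \emph{admissible} if it carries a pair $(g,f)$ such
that $\Ric_f>0$ and the boundary, which may be empty, is strictly convex.

For $\tilde g=e^{2\varphi}g$ and $\tilde f=f+(n-2)\varphi$, the formulas for a
conformal change \cite[1.159]{Be} give the identity of quadratic forms
\begin{equation}\label{conf}
\widetilde{\Ric}_{\tilde f}=\Ric_f-(\Delta_f\varphi)\,g-n\,d\varphi\,df
-\tfrac{n(n-2)}2\,d\varphi^2 .
\end{equation}
For a function $v>0$ we set
\begin{equation}\label{S}
\cS(g,v):=\Ric-\gamma\,\frac{\Delta v}{v}\,g,\qquad \gamma:=n^{-2}.
\end{equation}
Taking $f=0$ and $\varphi=\gamma\log v$ in (\ref{conf}), we find
$\widetilde{\Ric}_{\tilde f}\ge\cS(g,v)$. This known device (compare
\cite{CMT}) yields

\begin{lem}\label{spec}
A closed manifold which carries a pair $(g,v)$ with $\cS(g,v)>0$ is admissible.
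\end{lem}

\begin{prop}\label{cut}
Let $Y^n$ be admissible and let $Z\subset Y$ be a compact submanifold of
codimension $c\ge3$, transverse to $\partial Y$, with
$\partial Z=Z\cap\partial Y$. Then the complement of an open tubular
neighbourhood of $Z$, with its corners rounded, is admissible.
\end{prop}

\begin{proof}
\emph{The model.} For $(x,y)\in\R^{n-c}\times\R^c$ with $s:=|y|>1$, let
\[
w=s^{2-c},\qquad U=(1+w)^{4/(c-2)},\qquad h=\frac{1-w}{1+w}.
\]
The metric $g_*=dx^2+U\,dy^2$ is the product of a flat metric and the spatial
Schwarzschild metric, so $\Ric=\Hess h/h$. Thus $f_*=-\log h$ satisfies
$\Ric_{f_*}=\frac12df_*^2$. Since $hU^{(c-2)/2}=1-w^2$ increases with $s$ and
$U\le16$, we have
\[
\Delta_{f_*}s^{-1/2}\le U^{-1}\Delta_{\R^c}\,s^{-1/2}\le-\tfrac1{64}\,s^{-5/2}.
\]
Put $\varphi=as^{-1/2}$, $\hat g=e^{2\varphi}g_*$ and $F=f_*+(n-2)\varphi$. If
$a>0$ is small, then (\ref{conf}) and the Cauchy--Schwarz inequality give a
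constant $\kappa>0$ with
\begin{equation}\label{model}
\widehat{\Ric}_F\ \ge\ \tfrac a{64}\,s^{-5/2}g_*-n^2d\varphi^2\ \ge\
\kappa\,s^{-5/2}\hat g .
\end{equation}
At $s=1$ we have $(Us^2)'=0$ and $\varphi'<0$. Hence we can fix $s_0>1$ such
that $\{s\ge s_0\}$ has strictly convex boundary for $\hat g$.

\emph{The new metric.} Extend $(Y,g,f)$ and $Z$ slightly beyond $\partial Y$.
In a collar write $g=dt^2+g_t$, with $t$ increasing outwards and
$\partial_tg_t>0$. After an isotopy, $Z$ is a product in this collar. Let $r$
be the distance from $Z$. Let $k\ge0$ be a smooth quadratic form on $TY$ which,
along $Z$, is the squared length of the normal component, and which satisfies
$k(\partial_t,\cdot)=0$ in the collar. Since $\partial_t$ is tangent to $Z$, we
have $|\partial_tr|\le Cr$ near $\partial Z$. Choose a function $\lambda>0$ on
$Y$ with $\partial_t\log\lambda\ge C$ near $\partial Y$. For small $\rho>0$ put
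$s=r/(\rho\lambda)$, and on $\{s\ge s_0\}$ define
\[
g_\rho=e^{2\chi\varphi(s)}\big(g+\chi\,(U(s)-1)\,k\big),\qquad
f_\rho=f+\chi F(s).
\]
Here $\chi=\chi(r)$ equals $1$ for $r\le r_0$ and $0$ for $r\ge2r_0$. We first
choose $r_0$ small and then $\rho$. On $\{r\ge r_0\}$ the new pair converges
smoothly to $(g,f)$ as $\rho\to0$, so only $\{r\le r_0\}$ has to be considered.

\emph{The curvature.} Fix a point $p$ with $r(p)=r_1\le r_0$ and
$s(p)=s_1\ge s_0$. Use Fermi coordinates at its foot point, divided by $r_1$.
Near $p$ the data
\[
r_1^{-2}g,\qquad r_1^{-2}k,\qquad f-f(p),\qquad \lambda/\lambda(p)
\]
differ by $O(r_1)$ in $C^2$ from the flat data $dx^2+dy^2$, $dy^2$, $0$, $1$.
As functions of $s/s_1$, the profiles $\varphi$, $U-1$, $F$ have $2$-jets of
size $O(s_1^{-1/2})$. The difference $\Ric_{f_\rho}(g_\rho)-\Ric_f(g)$ at $p$
is a smooth function of the jets of the data and of the profiles, and it
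vanishes when the profiles do. It therefore differs by $O(r_1s_1^{-1/2})$ from
its value for the flat data. By (\ref{model}), that value is at least
$\kappa s_1^{-1/2}(dx^2+dy^2)$. So the difference is positive if $r_0$ is
small, independently of $\rho$.

\emph{The boundary.} After rescaling by $(\rho\lambda)^{-1}$ at any of its
points, the face $\{s=s_0\}$ converges to the boundary of the model, so it is
strictly convex for small $\rho$. Along $\partial Y$ we have $\partial_ts\le0$,
hence $\partial_tU\ge0$ and $\partial_t\varphi\ge0$. On $Z$ the number
$k(\xi,\xi)=\min_{\zeta\in T\partial Z}g_t(\xi+\zeta,\xi+\zeta)$ is
nondecreasing in $t$ for $\xi\in T\partial Y$. Thus
$\partial_tk\ge-C'r\,g_t$. It follows that $\partial Y$ stays strictly convex
if $r_0$ is small. The two faces meet transversally. Near their intersection
they have strictly convex defining functions, and a regularized maximum of
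these rounds the corner in a strictly convex way.
\end{proof}

We denote the disc and sphere bundles of a vector bundle $V$ by $D(V)$ and
$S(V)$. Corners of $D(V)$ are always rounded.

\begin{prop}\label{cap}
Let $Y$ be admissible and let $V\to Y$ be a vector bundle of rank $q+1\ge3$.
Then $\partial D(V)$ admits a metric of positive Ricci curvature.
\end{prop}

\begin{proof}
Consider a bundle over a compact manifold $(B,g)$ with compact fibre
$(E^d,g_E)$ and a connection with isometric holonomy. For a function $h>0$ on
$B$, form the metric $g+\eps^2h^2g_E$. It is $h^2$ times the canonical
variation of a submersion with totally geodesic fibres over $(B,h^{-2}g)$. By
\cite[9.70, 1.159]{Be}, the horizontal, mixed and vertical parts of its Ricci
tensor, in orthonormal frames, are
\begin{equation}\label{subm}
\Ric_g-d\,\frac{\Hess h}h+O(\eps^2),\qquad O(\eps),\qquad
\frac{\Ric_E}{\eps^2h^2}+O(1).
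\end{equation}

Now $\partial D(V)=S(V)\cup D(V|_{\partial Y})$. Take $h=e^{-f/q}$ and a metric
connection on $V$ which is a product near $\partial Y$. We have
$\Ric-q\Hess h/h\ge\Ric_f>0$. So for $E$ the unit sphere and $\eps$ small,
(\ref{subm}) is positive on $S(V)$.

On $D(V|_{\partial Y})$ let $E$ be the cap of polar angle $\theta\le\pi/4$ in
the $(q+1)$-sphere of radius $\sqrt2$. Its boundary is the unit sphere. The
function $u=\cos\theta-\cos(\pi/4)$ vanishes on $\partial E$ and satisfies
$\Delta_Eu<0$. We use the metric
\[
e^{2\psi}(g|_{\partial Y}+\eps^2h^2g_E),\qquad \psi=\eps\mu u,
\]
with a constant $\mu>0$. Before the conformal change, $|d\psi|=O(1)$ and
$\Delta\psi=\mu\Delta_Eu/(\eps h^2)$. The horizontal, mixed and vertical parts
of $\Hess\psi$ are $0$, $O(1)$ and $O(\eps^{-1})$. Hence the horizontal and
vertical Ricci curvatures are bounded below by positive multiples of
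$\eps^{-1}$ and $\eps^{-2}$, and the mixed ones are bounded. So $\Ric>0$ for
small $\eps$.

The boundaries of the two pieces are isometric. If $A>0$ is the second
fundamental form of $\partial Y$, the sum of their second fundamental forms is
\[
A-\frac{\mu}{2h}\,g\quad\text{horizontally},\qquad
\frac1{\sqrt2\,\eps h}+O(1)\quad\text{vertically},
\]
with no mixed part. It is positive if first $\mu$ and then $\eps$ are small.
By Perelman's gluing theorem (\cite{Pe}, see also \cite{BWW}), two compact
manifolds with $\Ric>0$ and isometric boundaries on which this sum is positive
can be glued to a manifold with $\Ric>0$.
\end{proof}

\begin{thm}\label{emb}
Let $N^n$, $n\ge6$, be closed, connected and admissible. Let $M\subset N$ be a
compact connected submanifold of codimension at least three, possibly with
boundary, with normal bundle $\nu$ and $2$-connected inclusion. Then
$\partial D(\nu\oplus V)$ admits positive Ricci curvature for every vector
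bundle $V\to M$ of rank at least three.
\end{thm}

\begin{proof}
Let $Y=D(\nu)\subset N$ and $W=N\setminus\operatorname{int}Y$. By general
position, $\partial Y$, $Y$, $W$ and $N$ are connected and have the same
fundamental group. Excision in the universal covers and the Hurewicz theorem
show that $(W,\partial Y)$ is $2$-connected. By Wall \cite[Theorem 3]{Wa}, a
compact $n$-manifold which is $j$-connected relative to its boundary,
$j\le n-4$, is built on that boundary from handles of index greater than $j$.
So $N$ arises from $Y$ by attaching handles of index at least three. Removing a
handle amounts to removing a tubular neighbourhood of its cocore, whose
codimension is the index. Thus $Y$ is admissible by Proposition \ref{cut}, and
we apply Proposition \ref{cap} to the pull-back of $V$ to $Y$.
\end{proof}

\section{Conical metrics along an immersed submanifold}

Consider a self-transverse immersion of a closed manifold, of codimension
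$c\ge3$, into a closed manifold $P^n$. We call its local branches
\emph{sheets}, and we fix commuting tubular neighbourhoods (compare \cite{KS}).
This means that a point $p$ on exactly $l$ sheets is the centre of an
\emph{adapted chart}
\[
(z,x_1,\dots,x_l)\in\R^{n-lc}\times(\R^c)^l
\]
which meets no other sheet, and in which the $i$-th sheet is $\{x_i=0\}$, its
tubular projection forgets $x_i$, and $x_i$ is an orthonormal linear fibre
coordinate. Such neighbourhoods are obtained by downward induction on $l$.
Along the $l$-fold points one chooses a tubular neighbourhood
$\nu_1\oplus\dots\oplus\nu_l\to P$ which takes the partial sums into the
sheets and extends the one inherited from the deeper strata.

Polar coordinates $x_i=r_i\theta_i$ define a compact manifold with corners
$X\to P$, whose interior is the complement of the sheets. The pull-back of $TP$
to $X$ is spanned by $\partial_z$, $\partial_{r_i}$ and
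$r_i^{-1}\partial_{\theta_i}$. Let $C_i$ be the inverse of the standard metric
on the sphere of the variable $\theta_i$. The objects $r_i$, $\partial_{r_i}$
and $C_i$ do not depend on the chart. We put $\sigma=\min_ir_i$.

A \emph{conical pair} $(g,v)$ consists of a smooth metric $g$ on the pull-back
of $TP$ to $X$ and a function $v>0$ on the interior of $X$. In adapted charts
we require
\[
v=a_0+\sum_{i=1}^la_ir_i^{-1/2},
\]
where all $a_i$ are smooth on $X$ and $a_1,\dots,a_l>0$. The \emph{model} of
the pair at the centre $p$ of such a chart is obtained by dropping $a_0$ and
freezing the other coefficients, including those of $g$ in the above frame, at
$z=0$, $r=0$. We say that $(g,v)$ has \emph{positive models} if each model
satisfies, for some $\kappa>0$,
\begin{equation}\label{pos}
\cS(g,v)\ge\kappa\,\sigma^{-2}g .
\end{equation}

Around an interior point $y$ we shall use \emph{scaled coordinates}. These are
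$z/\sigma(y)$, $r_i/\sigma(y)$, and normal coordinates on the $i$-th sphere
multiplied by $r_i(y)/\sigma(y)$. On a ball of fixed small radius,
$\sigma(y)^{-2}g$ and $v/v(y)$ are then uniformly positive and uniformly
bounded in $C^2$. The tensor $\cS$ is a continuous function of their $2$-jets.
Consequently,
\begin{itemize}
\item[$(*)$] the estimate (\ref{pos}) persists, with $\kappa/2$, under
perturbations which are sufficiently $C^2$-small in scaled coordinates.
\end{itemize}
Near $p$, a conical pair is such a perturbation of its model. So a pair with
positive models satisfies (\ref{pos}) near $\partial X$.

\begin{lem}\label{slow}
Let $(g_t,v_t)$, $0\le t\le1$, be a smooth family of conical pairs with
positive models. Suppose that some conical pair with $\cS>0$ agrees with
$(g_0,v_0)$ near $\partial X$. Then some conical pair with $\cS>0$ agrees with
$(g_1,v_1)$ near $\partial X$.
\end{lem}

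\begin{proof}
By $(*)$ and compactness, (\ref{pos}) holds near $\partial X$ uniformly in $t$.
Let $\tau:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$. Near $\partial X$, substitute the function
$t=\tau(\alpha\log v_0)$ into $(g_t,v_t)$. As $\alpha\to0$, the set where
$t\ne0$ shrinks to $\partial X$. The first two derivatives of $t$ in scaled
coordinates are $O(\alpha)$. Hence $(*)$ applies for small $\alpha>0$.
\end{proof}

Most of our models are warped products. Let $H$ be a flat metric on an open
subset of a vector space, let $b_1,\dots,b_l$ be positive functions on it, and
consider in total dimension $n$ the pair
\begin{equation}\label{warp}
g=H+\delta^2\sum_ib_i^2\,g_{S^{c-1}},\qquad v=\sum_ib_i^{-1/2}.
\end{equation}
Here we write $\sigma=\min_ib_i$ and $G_{ij}=\langle db_i,db_j\rangle_H$.

\begin{lem}\label{thin}
Let $\eta=\gamma/(8n(n+2))$. The pair (\ref{warp}) satisfies (\ref{pos}) with
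$\kappa=\eta$ in each of the following cases:
\begin{itemize}
\item[(i)] $G$ is the identity matrix, $\Hess_Hb_i=0$ and $\delta\le1$;
\item[(ii)] there are constants $K\ge\lambda\ge1$ such that, for all $i,j$,
\[
0\le G_{ij}\le K,\quad G_{ii}\ge\lambda,\quad b_i|\Hess_Hb_i|\le\eta\lambda,
\quad \delta^{-2}\ge K+\frac{n^2K^2}{4\eta}.
\]
\end{itemize}
\end{lem}

\begin{proof}
In case (i) put $\lambda=1$. Since $c\ge3$ and $G_{ij}\ge0$, in both cases
\[
\Delta b_i^{-1/2}=\tfrac34\,G_{ii}\,b_i^{-5/2}-\tfrac12\,b_i^{-3/2}
\Big(\Delta_Hb_i+(c-1)\sum_j\frac{G_{ij}}{b_j}\Big)
\le-\frac\lambda8\,b_i^{-5/2}.
\]
Hence $-\gamma\Delta v/v\ge(n+2)\eta\lambda\sigma^{-2}$. The Ricci tensor is
block diagonal. On the base it equals
$-(c-1)\sum_i\Hess_Hb_i/b_i\ge-n\eta\lambda\sigma^{-2}$. On the $i$-th sphere
its eigenvalue is
\[
(c-2)\,\frac{\delta^{-2}-G_{ii}}{b_i^2}-\frac{\Delta_Hb_i}{b_i}
-(c-1)\sum_{j\ne i}\frac{G_{ij}}{b_ib_j}.
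\]
This is nonnegative in case (i). In case (ii) it is at least
\[
\frac{n^2K^2}{4\eta\,b_i^2}-\frac{n\eta\lambda}{\sigma^2}-\frac{nK}{b_i\sigma}
\ \ge\ -\frac{(n+1)\eta\lambda}{\sigma^2}.\qedhere
\]
\end{proof}

Cover $P$ by finitely many adapted charts, allowing $l=0$. In each chart take a
bump function of $z,|x_1|^2,\dots,|x_l|^2$, and normalize these functions to a
partition of unity $\rho_\beta$. For $0<\delta\le1$ and $\Lambda\ge0$ we define
$g_{\delta,\Lambda}$ through its inverse,
\begin{equation}\label{std}
g_{\delta,\Lambda}^{-1}=\sum_\beta\rho_\beta\Big(\sum_a\partial_{z_a}^2
+\sum_i\partial_{r_i}^2+\Lambda\Big(\sum_i\partial_{r_i}\Big)^2
+\delta^{-2}\sum_ir_i^{-2}C_i\Big),
\end{equation}
where the squares are tensor squares taken in the chart $\beta$. The metric
$g_{1,0}$ is smooth on $P$. Each summand is invariant under the rotations of
its chart. So, near any point of the $i$-th sheet,
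\begin{itemize}
\item[$(**)$] if the functions $u,u'$ are independent of $\theta_i$, then so is
$g_{\delta,\Lambda}^{-1}(du,du')$.
\end{itemize}
Let $\chi\ge0$ be a cut-off function with small support, equal to $1$ near $0$.
For a constant $A>0$ put
\[
v_A=A+\sum_i\chi(r_i)\,r_i^{-1/2},
\]
the sum running over all nearby sheets. The models of
$(g_{\delta,\Lambda},v_A)$ have the form (\ref{warp}) with $b_i=r_i$,
$G_{ii}=1+\Lambda$, and $G_{ij}=\Lambda$ for $i\ne j$.

\begin{lem}\label{in}
Let $P$ have a metric $g$ with $\Ric>0$. Let $K\ge1+\Lambda$, and let $\delta$
satisfy the last inequality in Lemma \ref{thin}(ii). Then there is a conical
pair with $\cS>0$ which agrees near $\partial X$ with
$(g_{\delta,\Lambda},v_A)$ for some $A$.
\end{lem}

\begin{proof}
Put $g_t=(1-t)g+tg_{1,0}$. Let $d_{i,t}$ be the length of $x_i$ in the metric
which $g_t$ induces on the normal bundle, and let
$v_t=A+\sum_i\chi(r_i)d_{i,t}^{-1/2}$. At $t=1$ this is $v_A$. In each model the
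metric is Euclidean and $d_{i,t}$ is the distance from a linear subspace of
codimension $c$. Thus $\Delta d_{i,t}^{-1/2}\le-\frac14d_{i,t}^{-5/2}$ there,
and the models are positive. For the same reason $\Delta v_0<0$ near
$\partial X$. So $\Delta v_0$ has an upper bound independent of $A$, and
$\cS(g,v_0)>0$ for large $A$.

We apply Lemma \ref{slow} three times. The first family is $(g_t,v_t)$. The
second lowers the first parameter in (\ref{std}) from $1$ to $\delta$, and the
third raises the second parameter from $0$ to $\Lambda$. These two families
have positive models by Lemma \ref{thin}(i) and (ii), respectively.
\end{proof}

\begin{lem}\label{out}
Let $(g,v)$ be a conical pair with $\cS>0$. Suppose that all its models have
the form (\ref{warp}), with $H$ constant and $b_i=r_i$, and satisfy Lemma
\ref{thin}(ii) with fixed $\delta$, $K$ and $\lambda=1$. Then $P$ is admissible.
\end{lem}

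\begin{proof}
Interpolate linearly from $g^{-1}$ to $g_{\delta,0}^{-1}$ and from $v$ to $v_A$,
with $A=1$. The conditions on $G$ are convex, so the models remain positive.
Then raise $\delta$ to $1$, using Lemma \ref{thin}(i). By Lemma \ref{slow} we
may therefore assume that $(g,v)=(g_{1,0},v_A)$ near $\partial X$. Now $g$ is
smooth on $P$.

Take a cut-off function $\chi_1$ like $\chi$, with much smaller support, and put
\[
u_s=v+\sum_i\chi_1(r_i)\big((r_i^2+s^2)^{-1/4}-r_i^{-1/2}\big).
\]
For small $s>0$ this is a smooth positive function on $P$. On $\R^c$ we have
$\Delta(r^2+s^2)^{-1/4}\le-\frac14(r^2+s^2)^{-5/4}$. The differentials of the
components of $x_i$ are $g$-orthonormal along the $i$-th sheet. Hence
\[
\Delta u_s\le C-\tfrac18\sum_i(r_i^2+s^2)^{-5/4},\qquad
u_s\le C+\sum_i(r_i^2+s^2)^{-1/4}
\]
near the centre of each adapted chart, uniformly in $s$. It follows that
$\cS(g,u_s)>0$ on a fixed neighbourhood of the sheets for all small $s$.
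Outside this neighbourhood $u_s\to v$ smoothly. Lemma \ref{spec} completes the
proof.
\end{proof}

\section{The separation of the sheets}

For large $\Lambda$, the differences $r_i-r_j$ vary much more slowly in the
metric $g_{\delta,\Lambda}$ than the $r_i$ themselves. We use this to change the
pattern in which the normal spheres collapse.

\begin{thm}\label{sep}
Let $P^n$ be a closed connected manifold of positive Ricci curvature. Let
$\phi:M\to P$ be a self-transverse immersion of a closed connected manifold, of
codimension $c\ge3$ and with normal bundle $\nu$. Then there are a closed
connected admissible manifold $N^n$, an embedding $\iota:M\to N$ with normal
bundle $\nu$, and a continuous map $\pi:N\to P$ such that
$\pi\circ\iota=\phi$ and $\pi$ is bijective on $\pi_1$ and $\pi_2$.
\end{thm}

\begin{proof}
\emph{Step 1: The new radii.} Choose a smooth nondecreasing function
$\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, such that
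\begin{equation}\label{steep}
\vartheta'>1\quad\text{wherever}\quad \tfrac13\le\vartheta\le(\tfrac23)^{1/n}.
\end{equation}
Choose a smooth nonincreasing function $\zeta$, equal to $1$ on $(-\infty,1]$
and to $0$ on $[2,\infty)$. For $R\ge10$ and small $\eps>0$ we define
\begin{equation}\label{b}
B_i=3\prod_{j\ne i}\vartheta\Big(\frac{r_j-r_i}\eps\Big),\qquad
b_i=r_i-\eps\,\zeta\Big(\frac{r_i}{R\eps}\Big)(4-B_i).
\end{equation}
We have $b_i\le r_i$, with equality for $r_i\ge2R\eps$. A sheet with
$r_j\ge(2R+2)\eps$ does not affect $b_i$. Hence the $b_i$ do not depend on the
chart. Put
\[
X'=\{b_i\ge0\ \text{for all }i\}\subset\{\sigma\ge\eps\}\subset X .
\]

We claim that at each point of $X'$ the $db_i$ with $b_i=0$ are linearly
independent. By scaling we may take $\eps=1$. If $b_i=0$, then $r_i\le4$, so the
factor $\zeta$ in $b_i$ equals $1$ nearby. Only the sheet with the smallest
radius, say the first, can have $B_i\not\equiv0$ near the point. Thus
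$db_j=dr_j$ if $j\ne1$ and $b_j=0$. If $b_1=0$, then
$\sum_i\partial b_1/\partial r_i=1$, so $db_1\ne0$.

It remains to show that $\partial b_1/\partial r_1\ne0$ if $b_1=b_j=0$ for some
$j\ne1$. Write $B=B_1$ and $t_k=r_k-r_1$. Then $r_1=4-B$, $r_j=4$, and $r_k\ge4$
for all $k\ne1$. Hence $t_k\ge t_j=B$. If $B\le1$, then $B=t_j=0$. If $B\ge2$,
then $B=3$ and all $t_k\ge3$. In both cases $B_1$ is locally constant and
$\partial b_1/\partial r_1=1$. If $1<B<2$, then
$3\vartheta(B)^n\le B\le3\vartheta(B)$, and (\ref{steep}) gives
\[
\frac{\partial b_1}{\partial r_1}
=1-B\sum_{k\ne1}\frac{\vartheta'(t_k)}{\vartheta(t_k)}\le1-\vartheta'(B)<0 .
\]
This proves the claim. So $X'$ is a compact manifold with corners.

\emph{Step 2: The manifold $N$.} The set
\[
F=\{\,r_i=\eps\ \text{for one }i,\quad r_j\ge4\eps\ \text{for all }j\ne i\,\}
\]
is a boundary face of $X'$. Indeed, near such a point
\begin{equation}\label{nearF}
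b_i=r_i-\eps,\qquad b_j=r_j-4\eps\,\zeta(r_j/R\eps)\quad(j\ne i).
\end{equation}
The index $i$ is unique, so this face does not meet itself. Let $\pi:X'\to X$
replace each $r_i$ by $b_i$ and leave $z$ and the $\theta_i$ fixed. By
(\ref{nearF}), $\pi$ is a local diffeomorphism near $F$. It identifies $F$ with
the set of pairs consisting of a point of $\partial X$ and a local face through
that point.

Let $N$ be obtained from $X'$ by collapsing the $i$-th sphere wherever $b_i=0$.
We give $N$ a smooth structure as follows. Near a stratum
$\{b_i=0,\ i\in I\}$, the manifold $X'$ is the fibre product of the Euclidean
sphere bundles with $i\in I$, over a manifold with corners whose defining
functions are these $b_i$. Choose a retraction of this base onto its stratum
and isometries of the bundles with their pull-backs. We make these choices by
downward induction on $|I|$. At each stage we extend the choices inherited from
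deeper strata and, near $F$, those pulled back by $\pi$. Coordinates $z'$ on the
stratum and the vectors $x_i'=b_i\theta_i$ then form smooth charts. In this way
$N$ becomes a closed manifold with a self-transverse immersed submanifold of
codimension $c$, with adapted charts, and with associated manifold with corners
$X'$.

The map $\pi$ descends to a continuous map $N\to P$, which is a local
diffeomorphism near the image of $F$. This image is an embedded copy $\iota(M)$
of $M$ with normal bundle $\nu$, and $\pi\circ\iota=\phi$. The other new sheets
may still cross each other and $\iota(M)$.

\emph{Step 3: The homotopy groups.} Let
$\xi=\sum_i\zeta(r_i/3R\eps)\,\partial_{r_i}$. Wherever $r_i\le2R\eps$, we have
$\xi B_i=0$ and $\xi b_i\ge1$. So the flow of $\xi$ preserves $X'$ and carries
$X$ into $X'$. Hence the inclusion $X'\subset X$ is a homotopy equivalence. So
is $\pi:X'\to X$, which is homotopic to it by linear interpolation of the
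radii.

Since $c\ge3$, the maps $X'\to N$ and $X\to P$ are $2$-connected. By
transversality, the kernel of $\pi_2(X)\to\pi_2(P)$ is trivial if $c>3$. If
$c=3$, it is generated as a $\pi_1$-module by one normal sphere of $M$, because
$M$ is connected. That sphere corresponds to a normal sphere of $\iota(M)$,
which is null-homotopic in $N$. Thus $\pi:N\to P$ is bijective on $\pi_1$ and
$\pi_2$.

\emph{Step 4: The choice of $R$ and $\delta$.} Put $\Lambda=R^2$, and let $H$ be
the base metric of a model of $g_{\delta,\Lambda}$. Then
\[
|dr_i|_H^2=1+R^2,\qquad |dr_i-dr_j|_H^2=2\quad(i\ne j).
\]
Differentiating (\ref{b}), we obtain a constant $C$, independent of $R$,
$\delta$ and $\eps$, with
\[
|db_i-dr_i|_H\le C,\qquad |\Hess_Hb_i|\le C/\eps .
\]
The Hessian vanishes unless $b_i\le2R\eps$. We can therefore fix $R$ so large
that
\begin{equation}\label{G}
\tfrac12R^2\le\langle db_i,db_j\rangle_H\le2R^2,\qquad
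b_i|\Hess_Hb_i|\le2CR\le\tfrac12\eta R^2
\end{equation}
for all $i,j$ and $\eps$. Put $K=2R^2$ and fix $\delta$ as in Lemma
\ref{thin}(ii). By that lemma with $\lambda=R^2/2$, the pair (\ref{warp}) built
from the functions (\ref{b}) satisfies (\ref{pos}) with $\kappa=\eta$, for every
$\eps$.

\emph{Step 5: The curvature.} Let $(g,v)$ be the pair given by Lemma \ref{in}
for these $\delta$, $\Lambda$ and $K$. On the interior of $X'$ define
\begin{equation}\label{new}
g'^{-1}=g^{-1}+\delta^{-2}\sum_i(b_i^{-2}-r_i^{-2})\,C_i,\qquad
v'=v+\sum_i(b_i^{-1/2}-r_i^{-1/2}).
\end{equation}
Both are positive because $b_i\le r_i$.

Let $p$ lie on a sheet, and let $g_p$ be the model metric at $p$. Write
$g^{-1}=g_p^{-1}+E$ and $v=a_0+\sum_ir_i^{-1/2}$ near $p$. Then $g'^{-1}-E$ is the
inverse of the metric in Step 4, and $v'-a_0$ is the function in Step 4. Use
scaled coordinates with $b_i$ in place of $r_i$ and $\min_ib_i$ in place of
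$\sigma$. By (\ref{G}), the functions $b_i/b_i(y)$ and $b_i/r_i$ are bounded in
$C^2$ in these coordinates, uniformly in $\eps$ and $y$. In particular $(*)$
applies uniformly to the pairs of Step 4.

The coefficients of $E$ in the frame $\partial_z$, $\partial_{r_i}$,
$r_i^{-1}\partial_{\theta_i}$ are smooth on $X$ and vanish over $p$. Passing to
the frame with $b_i^{-1}\partial_{\theta_i}$ only multiplies them by factors
$b_i/r_i$. So $E$ and $a_0/v'(y)$ are arbitrarily $C^2$-small in scaled
coordinates on a sufficiently small neighbourhood $O_p$ of $p$, independently
of $\eps$. Hence $\cS(g',v')>0$ over $O_p$ for all small $\eps$. We also take
$O_p$ so small that $g=g_{\delta,\Lambda}$ and $(**)$ hold there.

Finitely many $O_p$ cover the sheets. We now fix $\eps$ so small that they cover
$\{\sigma\le2R\eps\}$. Elsewhere $(g',v')=(g,v)$. Thus $\cS(g',v')>0$ on the
whole interior of $X'$.

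Finally, near a point of the stratum $\{b_i=0,\ i\in I\}$, the differences
\[
g'^{-1}-\delta^{-2}\sum_{i\in I}b_i^{-2}C_i,\qquad v'-\sum_{i\in I}b_i^{-1/2}
\]
are smooth on $X'$. By $(**)$, the inner products of the $dz'_a$ and $db_i$ do
not depend on the $\theta_i$ with $i\in I$. They form a positive definite
matrix, since $g'^{-1}\ge g^{-1}$. So $(g',v')$ is a conical pair for $N$ whose
models have the form (\ref{warp}). The numbers $g'^{-1}(dr_i,dr_j)$ are the same
constants as for $H$. Hence (\ref{G}) gives $1\le g'^{-1}(db_i,db_j)\le K$. By
Lemma \ref{out}, applied to $N$, the manifold $N$ is admissible.
\end{proof}

\section{Metrics of positive Ricci curvature on sphere bundles}

We can now replace the embedding in Theorem \ref{emb} by homotopy data.

\begin{thm}\label{main}
Let $P^n$, $n\ge6$, be a closed connected manifold of positive Ricci curvature.
Let $M$ be a compact connected manifold of dimension at most $n-3$, possibly
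with boundary. Suppose that there are a $2$-connected map $\phi:M\to P$ and a
vector bundle $\nu\to M$ with
\begin{equation}\label{tang}
\phi^*TP\cong TM\oplus\nu .
\end{equation}
Then $\partial D(\nu\oplus V)$ admits a metric of positive Ricci curvature for
every vector bundle $V\to M$ of rank at least three. For closed $M$ this
manifold is the sphere bundle $S(\nu\oplus V)$.
\end{thm}

\begin{proof}
Let $\hat M=M$ if $M$ is closed, and otherwise let $\hat M$ be the double of $M$.
Pull back $\phi$ and $\nu$ by the folding map $\hat M\to M$. The pull-back of
$TM$ is stably isomorphic to $T\hat M$, and $n>\dim\hat M$. So (\ref{tang})
holds on $\hat M$. By Hirsch's theorem \cite{Hir}, $\phi$ is then homotopic to an
immersion of $\hat M$ with normal bundle $\nu$, which we may take
self-transverse. Theorem \ref{sep} embeds $\hat M$ with normal bundle $\nu$ in a
closed admissible manifold $N$. The inclusion $M\subset N$ is $2$-connected,
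because its composition with $\pi$ is. Now Theorem \ref{emb} applies.
\end{proof}

\begin{thm}\label{five}
Let $M$ be a closed, simply connected, stably parallelizable manifold. Then
$M\times S^k$ admits a metric of positive Ricci curvature for every $k\ge5$. If
$M$ is instead compact with boundary, the same holds for
$\partial(M\times D^{k+1})$.
\end{thm}

\begin{proof}
The case $m=\dim M\le2$ is trivial. For $m\ge3$ take $P=S^{m+3}$, a constant map
$\phi$, and trivial bundles $\nu$ and $V$ of ranks $3$ and $k-2$.
\end{proof}

\begin{cor}\label{tanhom}
Let $M$ and $Q$ be closed connected manifolds of the same dimension $m\ge3$, and
let $Q$ have positive Ricci curvature. Suppose that $\phi:M\to Q$ is
$2$-connected and that $\phi^*TQ$ is stably isomorphic to $TM$. Then
$M\times S^k$ admits positive Ricci curvature for every $k\ge5$.
\end{cor}

\begin{proof}
Take $P=Q\times S^3$ and trivial bundles $\nu$ and $V$.
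\end{proof}

\begin{cor}\label{any}
Let $M$ be any closed simply connected manifold of dimension $m\ge3$. Then every
linear $S^k$-bundle over $M$ with $k\ge2m-1$ admits positive Ricci curvature.
\end{cor}

\begin{proof}
Take $P=S^{2m}$ and a bundle $\nu$ of rank $m$ with $TM\oplus\nu$ trivial. Every
bundle of rank at least $2m$ over $M$ has the form $\nu\oplus V$.
\end{proof}

Here are some examples.

\begin{exa}
Every compact simply connected regular level set of a smooth map $\R^a\to\R^b$
is stably parallelizable. Its product with $S^5$ therefore has positive Ricci
curvature, whatever $a$ and $b$ are.
\end{exa}

\begin{exa}
Let $Q$ be any closed connected manifold of positive Ricci curvature and of
dimension at least three. Let $Z$ be closed, simply connected, stably
parallelizable and of the same dimension. The collapsing map $Q\#Z\to Q$
satisfies the hypotheses of Corollary \ref{tanhom}. So $(Q\#Z)\times S^5$ has
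positive Ricci curvature.
\end{exa}

\begin{exa}
Let $M$ be any closed simply connected manifold whose dimension $m\ge5$ is not
divisible by four. Since $\pi_m^s(M)\otimes\Q=H_m(M;\Q)$, some stably framed
manifold maps to $M$ with nonzero degree. The surgery group $L_m(\Q)$ vanishes.
So framed surgery turns this map into a rational homotopy equivalence $M'\to M$
with $M'$ simply connected (see \cite[\S13]{Su}, \cite{TW}). By Theorem
\ref{five}, $M\times S^5$ has the rational homotopy type of a closed manifold of
positive Ricci curvature.
\end{exa}

\begin{rem}
Our construction does not respect the action of $SO(k+1)$ on $M\times S^k$. For
$2\le k\le4$, a standard argument shows that the Dirac operator can forbid this
symmetry. An invariant metric is a warped product $g+h^2g_{S^k}$. If its Ricci
curvature is at least $\kappa>0$, then
$\mathrm{scal}_g-k\Delta h/h\ge m\kappa$ on $M^m$. Since
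$\int u^2\Delta h/h\ge-\int|du|^2$ for all $u$, the conformal Laplacian
$-\frac{4(m-1)}{m-2}\Delta+\mathrm{scal}_g$ is at least $m\kappa$ for $m\ge3$.
If $M$ is spin, Hijazi's inequality \cite{Hij} then gives
\[
\lambda^2\ge\frac{m^2\kappa}{4(m-1)}
\]
for every Dirac eigenvalue $\lambda$ of $(M,g)$. This is impossible on the
homotopy spheres with nonzero Dirac index \cite{Hit}, which are stably
parallelizable.
\end{rem}

\begin{rem}
Theorem \ref{five} fails for $k=1$ by Myers' theorem. We leave the cases
$k=2,3,4$ open: our proof uses three normal directions to separate the sheets
and three more in Proposition \ref{cap}. We also do not know whether the bound
in Corollary \ref{any} can be made independent of $m$.
\end{rem}

\end{document}
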